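# Renormalized Mass and Infraparticle Structure in Lattice QED with Pair Creation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study scalar QED on $\mathbb Z^4$, with massless photons and vacuum polarization, in infinite volume. For every value of the fine structure constant and sufficiently heavy charges, we prove that the energy $E(\vec P)$ of the dressed particle is analytic and that its renormalized mass is finite. We also determine the infrared singularity of the charged propagator. It is the Bloch–Nordsieck power law, with the renormalized charge and the velocity $\nabla E(\vec P)$.

## I. The problem, the model, and the plan of the proof

This paper concerns the mass shell of a charged particle in quantum electrodynamics (QED) with a polarizable vacuum. For nonrelativistic QED at small coupling, Fröhlich and Pizzo [15] proved that the energy of a dressed electron is twice differentiable and strictly convex near zero momentum, with no infrared cutoff. Their argument uses the fact that the radiation field is free in the absence of the electron. The soft photon cloud can then be removed by an explicit Bogoliubov transformation.

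Once pairs can be created, the photons interact with each other and the charge is renormalized. One still expects a smooth mass shell, with a continuum of soft photons attached to it according to a universal power law. We prove this for non-compact lattice scalar QED. As in [15], the particle has no spin and the ultraviolet cutoff is fixed.

*Main results*

Let the fine structure constant $\alpha>0$ be arbitrary, and let the hopping parameter $\kappa$ be small enough. Let $E(\vec P)$ be the lower edge of the spectral measure of Dirac's gauge-invariant charged field at momentum $\vec P$.

1) The function $E$ is real analytic on the whole Brillouin zone.

2) Its Hessian at $0$ is $m_r^{-1}\mathbf 1$, with $0<m_r<\infty$.

3) The spectral weight of $[E(\vec P),E(\vec P)+\omega]$ is asymptotic to a positive multiple of $\omega^{\beta(\vec P)}$ as $\omega\downarrow0$, where
$$\beta(\vec P)=\frac{\alpha_r}{\pi}\Big(\frac1v\log\frac{1+v}{1-v}-2\Big),\qquad v=|\nabla E(\vec P)|,\tag{I.1}$$
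and $\alpha_r$ is the renormalized fine structure constant. Thus a moving charge is an infraparticle.

Earlier theorems on the regularity of the mass shell concern a particle coupled to a free field. Besides [15], these include [2, 6], and the proof of analyticity for the Nelson model by Abdesselam and Hasler [1]. Absence of a ground state at nonzero velocity is proved in [16]. In relativistic QED, infraparticle behavior was derived from general assumptions in [5, 13]. The exponent (I.1) goes back to [3]; a recent perturbative computation in scalar QED is in [23].

With dynamical matter, Dimock and Hurd [10] analyzed the long-distance behavior of the photon field. The closest work is that of Fröhlich and Marchetti [12]. They constructed charged sectors of non-compact lattice QED, proved exponential upper and lower bounds on the charged two-point function, and argued heuristically for a power-law correction. To our knowledge, the literature contains no proof of 1)–3) in a four-dimensional theory with pair creation and massless photons.

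### I.1 Definition of the model

*Units*

We set $\hbar$, $c$ and the lattice spacing equal to $1$. The charge is $q=(4\pi\alpha)^{1/2}$.

*Photon field*

Sites are written $x=(x^0,\vec x)\in\mathbb Z^4$, cells are labelled by their base points, and $\partial_\mu$ is the forward difference. Let $\Pi=d(-\Delta)^{-1}d^*$ be the orthogonal projection onto closed 2-forms in $\ell^2$. The free field strength $F$ has the centered Gaussian law $\mu_0$ with covariance $\Pi$. Its pairing with a 2-form $S$ is denoted by $F(S)$.

The potential in the Coulomb gauge is
$$A_\mu=\sum_{j=1}^3(-\Delta_3)^{-1}\partial_j^*F_{j\mu},\qquad dA=F.$$
Thus $A_\mu(x)=F(s_{x,\mu})$, where $s_{x,\mu}$ is supported in the time slice $x^0$. It decays like $|\vec y-\vec x|^{-2}$, and its spatial differences decay like $|\vec y-\vec x|^{-3}$.

*Charged field*

Let $\Lambda\subset\mathbb Z^4$ be finite and $0<\kappa<1/8$. The joint law of $F$ and $\phi\in\mathbb C^\Lambda$ is proportional to
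$$\exp\Big(-\sum_x|\phi_x|^2+\kappa\sum_{|x-y|=1}\bar\phi_xe^{iqA_{xy}}\phi_y\Big)\,d\phi\,d\mu_0(F).$$
In this gauge, $\phi$ coincides with Dirac's dressed field. Integration over $\phi$ gives $d\mu_\Lambda\propto e^{-V}d\mu_0$, with
$$V=-\sum_{\omega\subset\Lambda}\frac{\kappa^{|\omega|}}{|\omega|}\cos qA(\omega).\tag{I.2}$$
The sum runs over closed walks with a base point, which we call loops. We write $\langle\cdot\rangle$ for the limit $\Lambda\uparrow\mathbb Z^4$, constructed in Section II.

The charged propagator at time $T$ and momentum $\vec P$ is
$$G_T(\vec P)=\sum_{\vec x}e^{-i\vec P\cdot\vec x}\langle\phi_0\bar\phi_{(T,\vec x)}\rangle=\sum_\gamma\kappa^{|\gamma|}e^{-i\vec P\cdot\xi(\gamma)}\langle e^{iqA(\gamma)}\rangle .\tag{I.3}$$
Here $\gamma$ runs over walks from $0$ to the slice $T$, and $\xi(\gamma)$ is the spatial displacement. By reflection positivity (Section III),
$$G_T(\vec P)=\int e^{-T\lambda}\,d\rho_{\vec P}(\lambda),\qquad\vec P\in\mathbb R^3,\tag{I.4}$$
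where $\rho_{\vec P}\ge0$ is the energy distribution at momentum $\vec P$ of the state created by the dressed field.

*Notations*

1) Constants $C,c$ may depend on $\alpha$, but on no other parameter. Cumulants are written $\langle O_1;\dots;O_n\rangle$.

2) For $X=\{t_1<\dots<t_n\}\subset\mathbb Z$, let $\overline X$ be the integer interval $[t_1,t_n]$, and put
$$\Xi(X)=\prod_{i<n}(1+t_{i+1}-t_i).$$
The function $\Xi$ increases with $X$, and $|\overline X|\le\Xi(X)$. Also $\Xi(X\cup X')\le\Xi(X)\Xi(X')$ if $X\cap X'\neq\emptyset$, since $\log\Xi$ is the weight of a minimal spanning tree for the edge weights $\log(1+|s-t|)$.

3) For a translation-invariant function $\varphi\ge0$ of finite sets,
$$\|\varphi\|_{R,a}=\sum_{X:\,0\in\overline X}\varphi(X)R^{|X|}\Xi(X)^a .$$

4) We fix $\nu=1/100$ and $\mathcal S=\{\vec P\in\mathbb C^3:|\operatorname{Im}P^j|<1,\ j=1,2,3\}$.

### I.2 Outline of the proof

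We regard the world line in (I.3) as a one-dimensional system. Its weights are complex, and its many-body interactions have long range. To expand it, we need each interaction to depend analytically on the spatial separations of the pieces involved, with a radius proportional to their time separations. For a free photon field this can be read off from the propagator. For the interacting field it is the main difficulty.

Two kinds of estimates are combined. Cumulants decay in time at real separations. Moments extend boundedly to complex separations, by a spectrum condition. Direct interpolation between the two loses a power of $n!$ at order $n$. We avoid this loss by removing the exchange of one dressed photon and passing to *free* cumulants. These still decay, and they are sums of only $C^n$ products of moments. The one-photon exchange is then restored, and it produces the factor $T^{-\beta}$.

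Section II treats the vacuum, and Section III the spectrum condition. The interpolation is carried out in Section IV. Section V proves the following statements. In them, $\alpha_r=Z_3\alpha$ with $Z_3$ from Proposition II.3, and $c_0=(-\Delta)^{-1}(0,0)$ on $\mathbb Z^4$.

**Theorem.** *For every $\alpha>0$ there is $\kappa_0>0$ with the following property. For $0<\kappa\le\kappa_0$ there are analytic functions $E,\beta,Z$ on $\mathcal S$, with $Z\ne0$, such that*
$$G_T(\vec P)=Z(\vec P)\,T^{-\beta(\vec P)}e^{-TE(\vec P)}\big(1+O(T^{-\nu})\big)\tag{I.5}$$
*uniformly on $\mathcal S$. For real $\vec P$ these functions are real, $Z>0$, and $\beta$ is given by (I.1). Moreover,*
$$\frac{\partial E}{\partial P^j}=2\kappa\,e^{-4\pi\alpha c_0/3}\,(1+o(1))\sin P^j\qquad(\kappa\to0),\tag{I.6}$$
*locally uniformly on $\mathcal S$.*

**Corollary.** *For real $\vec P$, one has $\min\operatorname{supp}\rho_{\vec P}=E(\vec P)$ and*
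$$\rho_{\vec P}\big([E(\vec P),E(\vec P)+\omega]\big)\sim\frac{Z(\vec P)}{\Gamma(1+\beta(\vec P))}\,\omega^{\beta(\vec P)}\qquad(\omega\downarrow0).$$
*There is an atom at $E(\vec P)$ if and only if $\vec P\in\pi\mathbb Z^3$. The renormalized mass is finite and positive, and $2\kappa m_r\to e^{4\pi\alpha c_0/3}$ as $\kappa\to0$.*

**Remark.** The spectral statements concern the subspace generated by space-time translates of the dressed field. Spin, masses small compared with the cutoff, and scattering theory are not treated.

## II. The interacting vacuum

### II.1 Infinite volume and Langevin dynamics

We call a real 2-form $S$ a *source of size $\ell\in\mathbb N$ at time $t$* if it has representatives $S',S''$, meaning $\Pi S=\Pi S'=\Pi S''$, which are supported in the slices $|t'-t|\le\ell$ and satisfy
$$\sum_{t'}\|S'(t')\|_{12/11}\le\ell^2,\qquad\sum_{t'}\|S''(t')\|_{8/5}\le\ell .$$
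The norms are those of $\ell^p(\mathbb Z^3)$.

For a loop, $qA(\omega)=F(S_\omega)$ with a source of size $\ell=C|\omega|$. Take $S_\omega=S'_\omega$ to be $q$ times a spanning surface within distance $\ell$ of the base point, chosen covariantly under translations. Then even $\|S'_\omega\|_1\le\ell^2$. Take $S''_\omega$ to be $q$ times the signed sum of the $s_{x,\mu}$ along $\omega$. Loops of length two have $S_\omega=0$. Hence, for small $\kappa$ and uniformly in $F$ and $\Lambda$,
$$|V''(x,y)|+\sum_z|V'''(x,y,z)|\le C\kappa^4e^{-|x-y|}.\tag{II.1}$$

We use the Ginibre inequality in the form of [14]. For a centered Gaussian measure weighted by $\exp\sum_jw_j\cos F(S_j)$, with $w_j\ge0$, any two variables $\cos F(S)$ have nonnegative covariance. So $\langle\cos F(S)\rangle_\Lambda$ increases with $\Lambda$.

By (II.1), the measures are uniformly log-concave and have uniform Gaussian tails. They therefore converge, with all moments, to a measure invariant under all lattice symmetries. The covariance operators $\mathcal C_\Lambda\le\Pi$ decrease, and so converge strongly to the limiting covariance $\mathcal C$. Correlations of $\phi$ converge by their walk expansions.

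We now use the dynamics of Conlon and Dabkowski [8]. Let $F_0(\tau)$ be the stationary Gaussian process with covariance $e^{-|\tau-\tau'|}\Pi$, and let $\mathbb E$ denote its expectation. For finite $\Lambda$, consider
$$F=F_0-\mathcal KV'(F),\qquad(\mathcal Kf)(\tau)=\int_0^\infty e^{-s}\,\Pi f(\tau-s)\,ds.\tag{II.2}$$
This equation has a unique solution with $\sup_\tau\|F(\tau)-F_0(\tau)\|_2<\infty$, by contraction. It is the stationary Langevin process of $\mu_\Lambda$, so $F(\tau)$ has law $\mu_\Lambda$. (Only finitely many coordinates differ from those of $F_0$.)

Write $V''=V''(F(\tau))$. The linear response operator is
$$\mathcal G=(1+\mathcal KV'')^{-1}\mathcal K=\Pi\mathcal G\Pi .$$
For $f$ independent of $\tau$, we have $\mathcal C_\Lambda f=\mathbb E\,\mathcal Gf$. In particular, $\|\mathcal C-\Pi\|\le C\kappa^4$.

**Lemma II.1.** *Put $g(x)=(1+|x|)^{-31/8}$. For small $\kappa$,*
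$$\sup_\tau|\mathcal Gf(\tau,x)|\le C\sum_yg(x-y)\sup_\tau|f(\tau,y)|.$$

*Proof.* We use weighted norms, following Conlon and Spencer [9]. The projection $\Pi$ is a Calderón–Zygmund operator. It is therefore bounded on $\ell^p$ for $1<p<\infty$, and on $\ell^2(w)$ with a norm controlled by the Muckenhoupt $A_2$ constant of $w$ [7].

Take $w(z)=g(z-x)/g(z-y)$. Its $A_2$ constant is bounded uniformly in $x,y$, because $31/8<4$. Indeed, on a ball of radius less than $|x-y|/4$, one of the two factors is comparable to a constant. On larger balls, $w$ and $1/w$ have bounded averages.

By (II.1), $V''$ has norm $O(\kappa^4)$ on $\ell^2(w)$. Thus $\mathcal G$ is bounded for the norm $\sup_\tau\|\cdot\|_{\ell^2(w)}$. Apply this to $f$ supported at $y$, use $w(y)/w(x)=g(x-y)^2$, and sum over $y$. ∎

### II.2 Cumulants along the time axis

An *observable at time $t$* is a function of one of the following two kinds:

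- *linear*: $\sum_\mu c_\mu A_\mu(t,\vec x)$, with $\sum_\mu|c_\mu|\le2q$;
- *local*: $e^{-C_1\ell}e^{iF(S)}$, with $S$ a source of size $\ell$ at time $t$.

**Proposition II.2.** *Given $\varepsilon>0$, let $C_1$ be large enough and then $\kappa$ small enough. There are translation-invariant functions $K_n$, $n\ge2$, such that*
$$|\langle O_1;\dots;O_n\rangle|\le K_n(t_1,\dots,t_n)$$
*for all observables $O_i$ at times $t_i$, except when $n=2$ and both are linear. With $X=\{t_1,\dots,t_n\}$,*
$$\sum_{t_2,\dots,t_n}K_n(t_1,\dots,t_n)\,|\overline X|\,\Xi(X)^{1/25}\le\varepsilon^nn!\,.\tag{II.3}$$

*Proof.* We work uniformly in finite $\Lambda$.

*Trees.* In (II.2), replace $V$ by $V-\sum_{i\ge2}\lambda_iO_i$, treating real and imaginary parts by multilinearity. The cumulant equals $\partial_{\lambda_2}\cdots\partial_{\lambda_n}\mathbb E\,O_1(F(0))$ at $\lambda=0$. Each mixed derivative of $F$ is $\mathcal G$ applied to derivatives of the $O_i$, or to derivatives of $V$ of order at least three, contracted with lower mixed derivatives of $F$.

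The cumulant is therefore a sum over trees. They have labelled vertices $1,\dots,n$, and unlabelled vertices of degree at least three, which are summed over loops. Linear observables are leaves.

Each vertex $v$ carries a function of one variable $F(S_v)$. Its derivatives are bounded by a weight, equal to $1$, $e^{-C_1\ell}$ or $\kappa^{|\omega|}$. By Lemma II.1, a term is bounded by the product of these weights and of a factor $C(|S_v|,g*|S_{v'}|)$ for each line. Since $\mathcal G=\Pi\mathcal G\Pi$, either representative may be used at each end of each line.

*Spatial sums.* Fix the shapes of the loops and the times $t_v$ of all vertices. Choose a line $e_*$ which maximizes $|t_v-t_{v'}|$. One of its ends, $v_*$, is not linear. Root the tree at $v_*$, and use $S'$ at the following ends:

- at $v_*$, for $e_*$ and, if $v_*$ is a loop, for two further lines;
- at every other loop, for the line toward $v_*$ and for two further lines.

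Use $S''$ everywhere else, and split all representatives into time slices. Young's inequality gives
$$\|g(t,\cdot)*f\|_p\le C(1+|t|)^{-11/4+3/p}\|f\|_{8/5},\qquad p=2,\ \tfrac83,\ 12.\tag{II.4}$$
The three decay exponents are $5/4$, $13/8$ and $5/2$.

Sum over the spatial positions of the loops, starting from the leaves. Each subtree produces a function in $\ell^{8/5}(\mathbb Z^3)$. To see this, estimate the incoming lines in $\ell^{8/3}$. Those paired with $S''$ give bounded factors. At a loop, the two incoming lines paired with $S'\in\ell^1$ give a product in $\ell^{4/3}\subset\ell^{8/5}$.

At $v_*$, estimate $e_*$ in $\ell^{12}$. If $v_*$ is a loop, estimate its two further lines in $\ell^2$, which controls the last spatial sum.

Each line now carries $C(1+|\Delta_e|)^{-5/4}$, where $\Delta_e$ is the difference of the slice times at its ends. The line $e_*$ carries $C(1+|\Delta_{e_*}|)^{-5/2}$. Each end also carries a slice norm.

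*Time sums.* The slice norms of $S'$ are at most $\ell^2$, and they occur at most three times per vertex. Those of $S''$ are bounded by an integer-valued profile with sum at most $4\ell$. There are at most $C^\ell$ such profiles. For small $\kappa$, the loops of size $\ell$ with a given base point have total weight at most $e^{-C_1\ell}$.

Define $K_n$ by summing the resulting bounds over trees, vertex types, sizes, profiles, slice times and the times of the loops. This depends only on $t_1,\dots,t_n$. By the choice of $e_*$ and the properties of $\Xi$,
$$|\overline X|\,\Xi(X)^{1/25}\le C^{\,n+\sum_v\ell_v}(1+|\Delta_{e_*}|)\prod_e(1+|\Delta_e|)^{1/25}.$$
After multiplication by this factor, every line is still summable. Sum over the at most $C^n$ assignments of representatives, and then over times, from the leaves toward vertex $1$. A nonlinear vertex of degree $d$ contributes at most
$$\sum_{\ell\ge1}C^\ell e^{-C_1\ell}(C\ell)^d\le d!\,(C/C_1)^d .$$

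There are at least $n-1$ lines, each with a nonlinear end, and there are $m\le n-2$ unlabelled vertices. By Cayley's formula, the sum of $\prod_vd_v!$ over trees is at most $\sum_mC^{n+m}(n+m)!/m!\le C^nn!$. So the left side of (II.3) is at most $C^nC_1^{-(n-1)}n!$. ∎

### II.3 Charge renormalization

The next statement is a homogenization result of the type proved for gradient fields in [19].

**Proposition II.3.** *There is $Z_3\in[1-C\kappa^4,1]$ such that the Fourier symbols satisfy*
$$\|\hat{\mathcal C}(k)-Z_3\hat\Pi(k)\|\le C|k|^{1/2}\quad\text{for almost every }k\in[-\pi,\pi]^4 .$$

*Proof.* Let $0\le\chi\le1$ be smooth and radial, supported in the unit ball, and equal to $1$ near $0$. For $r\ge1$, write $\Pi=\Pi_<+\Pi_>$, where $\Pi_>$ has symbol $\chi(rk)\hat\Pi(k)$. Split $\mathcal K$ accordingly. Then
$$\|\Pi_>\|_{4/3\to2}\le C/r,\qquad\|[\Pi_<,x^\mu]\|\le Cr,$$
the first bound following from the Hausdorff–Young inequality. In this proof, $x$ denotes the center of a plaquette.

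Let $f\in\ell^2$, $u=\mathcal Gf$ and $M=V''u$. We first show that
$$\mathbb E\|\Pi_>(M(\tau)-\mathbb EM)\|_2^2\le Cr^{-2}\|f\|_2^2.\tag{II.5}$$
A Cameron–Martin variation of $F_0$ of norm one induces a variation $\dot F$ with $\sup_\tau\|\dot F(\tau)\|_2\le2$. The variation of $M$ is
$$\dot M=(1+V''\mathcal K)^{-1}V'''(\dot F,u).$$
By (II.1), $\sum_z\|V'''(\delta_z,u)\|_{4/3}^2\le C\|f\|_2^2$.

Expand the inverse in a Neumann series. Its $n$-th term is an average, over Langevin times, of operators of norm at most $2^{-n}$ on $\ell^{4/3}$. Hence the derivative of $\Pi_>M(\tau)$ has Hilbert–Schmidt norm at most $C\|f\|_2/r$. The Gaussian Poincaré inequality gives (II.5).

Since $u=\mathcal K(f-M)$ and $\mathcal C_\Lambda f=\Pi(f-\mathbb EM)$,
$$(1+\mathcal K_<V'')u=(\Pi_<+\Pi_>\mathcal C_\Lambda)f-\mathcal K_>(M-\mathbb EM).$$
Put $\Sigma=\mathbb E\,V''(1+\mathcal K_<V'')^{-1}$, acting on forms independent of $\tau$. Its Neumann series and (II.5) give
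$$\|\Sigma\|\le C\kappa^4,\quad\|[\Sigma,x^\mu]\|\le Cr,\quad\|\Pi-\mathcal C_\Lambda-\Pi\Sigma(\Pi_<+\Pi_>\mathcal C_\Lambda)\|\le C/r.\tag{II.6}$$

As $\Lambda\uparrow\mathbb Z^4$, a weak limit point of $\Sigma$ satisfies (II.6) with $\mathcal C$ in place of $\mathcal C_\Lambda$. The real operators satisfying these bounds form a convex, weakly compact set, which is invariant under lattice symmetries. By averaging, we may take $\Sigma$ invariant.

Its symbol is then Lipschitz with constant $Cr$. The hypercubic group acts irreducibly on $\bigwedge^2\mathbb C^4$, so $\hat\Sigma(0)$ is a real scalar $\sigma_r$. For $|k|\le c/r$, (II.6) becomes
$$\hat{\mathcal C}(k)=(1+\sigma_r)^{-1}\hat\Pi(k)+O(r|k|+1/r).$$
It follows that $|\sigma_r-\sigma_{r'}|\le C/r$ for $r'>r$. Set $Z_3=\lim_r(1+\sigma_r)^{-1}$ and choose $r=|k|^{-1/2}$. Finally, $Z_3\le1$ because $\mathcal C\le\Pi$. ∎

## III. Reflection positivity and a spectrum condition

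We need reflection positivity in the planes $x^0=0$, $x^0=\frac12$ and $x^0+x^j=0$. The arguments are those of [11, 21]. It suffices to consider symmetric finite sets $\Lambda$.

Under $\mu_0$, the slices $A_0(t,\cdot)$ are independent of each other and of $\vec A$. In spatial momentum space, $\vec A$ has covariance
$$\frac{e^{-\omega|t|}}{2\sinh\omega}\Big(\delta_{ij}-\frac{d_i\bar d_j}{|d|^2}\Big),\qquad d_j=e^{ik_j}-1,\quad2\sinh\frac\omega2=|d|.\tag{III.1}$$
This covariance is reflection positive in both time planes. For $x^0=0$, the matter action splits between the two half-spaces. For $x^0=\frac12$, expand the exponential of the crossing hopping terms and integrate over $A_0(0,\cdot)$. Each term is a monomial times its reflected conjugate, with a positive Gaussian coefficient.

For a diagonal plane, we consider only functions of $F$. Obtain $\mu_0$ from the action $\frac12\|dA\|^2+\epsilon\|A\|^2$ by letting $\epsilon\downarrow0$. No link crosses the plane. A plaquette cut by the reflection $\theta$ contributes a positive definite kernel $e^{-(a-\theta a)^2/2}$. This proves positivity.

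The Osterwalder–Schrader construction now gives a Hilbert space with a vacuum $\Omega$, a transfer operator $0\le\mathsf T\le1$, and spatial translations $U(\vec x)=e^{i\vec x\cdot\mathsf P}$, where $\mathsf P\in[-\pi,\pi]^3$. The spectral theorem gives (I.4) for almost every $\vec P$. Continuity of the moments extends it to every $\vec P$.

Let $\mathcal H_0$ be the subspace generated by functions of $F$. Suppose that $O$ depends on $F$ in the slab $0\le x^0\le n$ and $|O|\le1$. Then translation by $(n,\vec x)$, followed by multiplication by $O$, defines a contraction on $\mathcal H_0$. This is the usual consequence of the iterated Schwarz inequality.

Diagonal transfer operators are used in [22] to bound differences of two-point functions. Here they give a bound on the whole vacuum spectrum.

**Lemma III.1.** *On $\mathcal H_0$, one has $|\mathsf P^j|\le15(1-\mathsf T)$. Consequently,*
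$$\|\mathsf T^nU(\vec y)\|\le1\quad\text{for }\vec y\in\mathbb C^3\text{ with }|\operatorname{Im}y^j|\le n/45,\ j=1,2,3.\tag{III.2}$$

*Proof.* Let $f$ be a bounded local function of $F$ in $x^0\ge0$. Let $\varrho$ be its spectral measure for the normal contraction $\mathsf TU(e_j)$. Then $\int z^a\bar z^b\,d\varrho$ is a correlation of two fixed local functions at separation $a(e_0+e_j)+b(e_0-e_j)$.

Consider the Hilbert space associated with the plane $x^0+x^j=0$. There the shifts by $e_0$ and $e_j$ are adjoint contractions. So the shift by $e_0+e_j$ has spectrum in $[0,1]$, and the shift by $e_0-e_j$ is unitary. Hence there is $a_0$, depending on the support of $f$, such that for all polynomials $p,\tilde p$,
$$\Big|\int z^{a_0}p(z)\tilde p(\bar z)\,d\varrho\Big|\le\|f\|_\infty^2\sup_{[0,1]}|p|\,\sup_{|z|\le1}|\tilde p| .$$
Choose $\tilde p(\bar z)=\overline{z^{a_0}p(z)}$, replace $p$ by $p^n$, and let $n\to\infty$. For nonzero $z_0\in\operatorname{supp}\varrho$, we obtain
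$$|p(z_0)|^2\le\sup_{[0,1]}|p|\,\sup_{|z|\le1}|p| .$$

By uniform approximation, this applies to $p(z)=(1-r\bar z_0z)^{-1}$ with $r<1$. Since $|1-z_0|\le2|1-yz_0|$ for $y\in[0,1]$,
$$|1-z_0|\le\frac{2(1-r|z_0|^2)^2}{1-r|z_0|}\le8(1-r|z_0|).$$
Let $r\to1$. The vectors $f$ are dense, so $|1-\mathsf Te^{i\mathsf P^j}|\le8(1-\mathsf T)$. Thus $|1-e^{i\mathsf P^j}|\le9(1-\mathsf T)$, and the first claim follows because $9\pi/2<15$. For (III.2), use $\mathsf T\le e^{-(1-\mathsf T)}$. ∎

Let $D_{\mu\mu'}(x)=\langle A_\mu(0)A_{\mu'}(x)\rangle$. For $t>0$, the continuum transverse propagator is
$$D^0_{ij}(t,\vec x)=\frac1{16\pi^3}\int_{S^2}\frac{\delta_{ij}-n_in_j}{(t-i\vec n\cdot\vec x)^2}\,d\vec n,\qquad D^0_{0\mu}=D^0_{\mu0}=0.\tag{III.3}$$

**Proposition III.2.** *For $t\ge1$, uniformly in $\vec x$,*
$$|D(t,\vec x)-Z_3D^0(t,\vec x)|\le Ct^{-41/20},\qquad|D_{00}(t,\vec x)|\le C\kappa^4 .$$

*Proof.* The second bound follows from $\|\mathcal C-\Pi\|\le C\kappa^4$. By Lemma II.1 and the decay of $s_{x,\mu}$,
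$$|D(t,\vec x)|\le C\sum_{\vec z}\frac{g(t,\vec z)}{1+|\vec z-\vec x|}\le Ct^{-15/8}.$$
So the vectors defined by $A_\mu(0)$ satisfy $\|\mathsf T^nA_\mu(0)\|^2\le Cn^{-15/8}$. By Lemma III.1, $\mathsf T^n(1-\mathsf T)$ and $\mathsf T^n(1-U(e_j))$ have norm $O(1/n)$. Hence all first differences of $D$ are $O(t^{-23/8})$. The same holds for the free propagator $D^{\rm free}$.

Convolve $D-Z_3D^{\rm free}$ with a smooth probability kernel of radius $r=t^{0.82}$. For large $t$, this changes its value at $(t,\vec x)$ by $O(rt^{-23/8})$. By Proposition II.3, its symbol is $O(|k|^{1/2}|\vec k|^{-2})$, so the convolution is $O(r^{-5/2})$. Both terms are $O(t^{-41/20})$. Finally, expansion of (III.1) at $\vec k=0$ gives $D^{\rm free}=D^0+O(t^{-3})$. ∎

## IV. Interactions along the world line

### IV.1 Atoms

Fix $0<\delta\le\frac12$, to be chosen small. *Level $t$* is the set of links between the slices $t$ and $t+1$. A level $0\le t<T$ is a *cut* of a walk in (I.3) if the walk crosses it exactly once.

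Split a walk that has a cut into *pieces*, immediately after each cut link. The *excess* $\operatorname{ex}$ of a walk is its length minus its time advance. A piece with advance $n$ has excess at least $2(n-1)$.

We group the pieces into *atoms* as follows.

- The first piece is the *left atom*.
- The following pieces are collected into *bulk atoms*. A bulk atom ends at the first cut where its excess is at most $\delta$ times its advance.
- The remainder, if its length is nonzero, is the *right atom*.

An atom consisting of a single upward link is called *trivial*.

Let $I_a$ be the interval of levels through which the atom $a$ advances. For a left or right atom, extend this interval outward by $\lceil\operatorname{ex}(a)/\delta\rceil$ sites. The base times of all links of $a$ then lie in $I_a$.

By the stopping rule, a nontrivial atom with advance $n$ has excess at least $\max(1,\delta(n-1))$. Therefore every nontrivial atom satisfies
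$$\tfrac13\delta|I_a|\le\operatorname{ex}(a)\le\delta|I_a|,\qquad|\xi(a)|_1\le\delta|I_a|.\tag{IV.1}$$

Walks with a cut correspond bijectively to sets of nontrivial atoms with disjoint intervals, subject to the following rules. Bulk intervals lie in $[1,T-1]$. A left interval contains $0$ but not $T$, and a right interval contains $T$ but not $0$. The remaining levels in $[0,T-1]$ are filled by trivial atoms, and concatenation fixes the spatial positions.

For $t\in I_a$, put $\xi_t=\xi(a)/|I_a|$. Let $\vec x_t$ be the initial position of $a$ plus $(t-\min I_a)\xi_t$. Let $j_t\in\{0,1\}$ be the net number of crossings of level $t$. Outside the intervals, put $\xi_t=0$. Define
$$Y_t=q\,j_tA_0(t,\lfloor\vec x_t\rfloor)+q\,\xi_t\cdot\vec A(t,\lfloor\vec x_t\rfloor).$$
Then
$$qA(a)=\sum_{t\in I_a}Y_t+F(S_a),\tag{IV.2}$$
where $S_a$ is a source of size $\ell_a=C|I_a|$ at time $\min I_a$, and $S_a=0$ for a trivial atom.

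Indeed, the kernels $s_{x,\mu}$ give $S_a''$. The remainder current in (IV.2) has zero total spatial components and zero flux through each level. So $F(S_a)$ is a combination of the fields $\partial_iA_\mu$ and $\partial_0A_i=F_{0i}+\partial_iA_0$, with total coefficient $O(|I_a|^2)$. Their kernels lie in $\ell^{12/11}$, and this gives $S'_a$.

### IV.2 Free cumulants

Let $\mathcal A$ be a finite family of atoms with disjoint intervals, placed at arbitrary spatial positions. The atoms need not join. Put $E_C=q^2D_{00}(0)/2$, and define
$$m_{st}=Z_3q^2\,\xi_s\cdot D^0(t-s,\vec x_t-\vec x_s)\,\xi_t,$$
$$\mathcal W(\mathcal A)=\Big\langle\prod_{a\in\mathcal A}e^{iqA(a)}\Big\rangle\exp\Big(E_C\sum_tj_t+\sum_{s<t}m_{st}\Big).\tag{IV.3}$$
The times run over $X_{\mathcal A}=\bigcup_{a\in\mathcal A}I_a$.

Two subsets of $\mathbb Z$ *cross* if there are $t_1<t_2<t_3<t_4$ belonging alternately to them. They are *linked* if they cross or intersect.

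Order the atoms by time. The free cumulants $r(B)$ are defined by
$$\mathcal W(\mathcal A)=\sum_{\pi}\prod_{B\in\pi}r(B),\tag{IV.4}$$
where $\pi$ runs over the non-crossing partitions of $\mathcal A$. By Möbius inversion, $r(B)$ is a sum of at most $4^{|B|}$ products $\prod_{B'\in\pi}\mathcal W(B')$, with coefficients bounded by $4^{|B|}$ [20]. We put $r'(B)=r(B)-1$ if $|B|=1$, and $r'(B)=r(B)$ otherwise.

The following standard counting bound is used twice.

**Lemma IV.1.** *Let each element $b$ of a countable set have a weight $\varphi_b\ge0$, a finite support $X_b\subset\mathbb Z$, and a reach $X_b^*\supset X_b$. Suppose that $X_{b'}^*\cap X_b\ne\emptyset$ whenever $b'$ is adjacent to $b$, and that*
$$\sum_{b:\,t\in X_b^*}\varphi_be^{|X_b|}\le\varepsilon\le1\quad\text{for all }t.$$
*Then the sum of $\prod_b\varphi_b$ over connected finite families containing an element that reaches $t$ is at most $\varepsilon$.*

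*Proof.* By induction on the maximal cardinality, the connected families containing $b$ contribute at most $\varphi_b\exp\sum_{b'\sim b}\varphi_{b'}e^{|X_{b'}|}\le\varphi_be^{|X_b|}$. ∎

**Lemma IV.2.** *Given $R\ge1$ and $\varepsilon>0$, let $\delta$ and then $\kappa$ be small enough. There are $C_2\ge1$, independent of $\kappa$, and a function $r_0$ with $\|r_0\|_{R,1/50}\le\varepsilon$, such that*
$$|r'(B)|\le r_0(X_B)\prod_{a\in B\ \rm nontrivial}C_2^{|I_a|}$$
*for all spatial positions of the atoms.*

*Proof.* For nontrivial atoms, put $O_a=e^{-C_1\ell_a}e^{iF(S_a)}$ and let $|\lambda_a|=1$. Expand in cumulants, and collect the terms according to their set of times $X$:
$$\log\Big\langle e^{\,i\sum Y_t+\sum\lambda_aO_a}\Big\rangle+E_C\sum_tj_t+\sum_{s<t}m_{st}=\sum_X\psi_X .$$
Each $\psi_X$ depends only on the atoms meeting $X$ and on their $\lambda_a$.

Three kinds of terms are not covered by Proposition II.2. The terms $\lambda_a\langle O_a\rangle$ are $O(e^{-C_1})$. The terms $j_tE_C-\frac12\langle Y_t^2\rangle$ are $O(\delta)$. Finally, with $L=t-s$, Proposition III.2 gives
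$$|m_{st}-\langle Y_sY_t\rangle|\le C\delta L^{-41/20}+C\min(\kappa^4,L^{-41/20}).$$
Hence $|\psi_X|\le\bar\psi(X)$, where $\|\bar\psi\|_{eR,1/25}$ is as small as we wish. In particular, the series converges absolutely and represents the logarithm.

By (IV.2),
$$\mathcal W(\mathcal A)=\prod_{a\ \rm nontrivial}\Big(e^{C_1\ell_a}\oint\frac{d\lambda_a}{2\pi i\lambda_a^2}\Big)\prod_X\big(1+(e^{\psi_X}-1)\big).$$
Expand the last product. Group the chosen sets $X$ and all intervals $I_a$ into components under linking. These components define a non-crossing partition of $\mathcal A$, and the sum factorizes over its blocks. By (IV.4), $r(B)$ is the sum of the terms with one component. This is Lehner's description of free cumulants [18].

In $r'(B)$, the interval of each trivial atom is contained in a chosen set, and can be omitted. Give each chosen set the weight $e^{\bar\psi(X)}-1$. Give each nontrivial interval the weight $\varepsilon_1^{|I_a|}$, with $\varepsilon_1$ small, and absorb $2\varepsilon_1^{-|I_a|}e^{C_1\ell_a}$ into $C_2^{|I_a|}$. Let $r_0(X)$ be the total weight of the connected families with union $X$.

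If $X'$ is linked to $X$, then $\overline{X'}$ meets $X$. Consequently $\Xi(X\cup X')\le\Xi(X)\Xi(X')^2$. Apply Lemma IV.1 with reach $\overline X$, after multiplying the weights by $R^{|X|}\Xi(X)^{1/25}$. ∎

### IV.3 Dependence on the displacements

**Lemma IV.3.** *Let $0<\theta<1$. Suppose that $h:\mathbb Z^N\to\mathbb C$ satisfies $|h|\le M_0$, and that its forward differences satisfy $|\partial^mh|\le M_1\prod_jm_j!\,\rho_j^{-m_j}$ for all multi-indices $m$. Then*
$$|\partial^mh|\le M_0^{1-\theta}(2^NM_1)^\theta\prod_jm_j!\,(c_\theta\rho_j)^{-m_j},$$
*where $c_\theta>0$ depends only on $\theta$.*

*Proof.* Fix $x$, and consider the entire function $H(w)=(e^{w\cdot\partial}h)(x)$. If all $w_j\ge0$, it is a Poisson average of $h$, so $|H|\le M_0$. If all $|w_j|\le\rho_j/2$, its Taylor series gives $|H|\le2^NM_1$.

Substitute $w_j=\frac12\rho_j\tanh^2s_j$. The first bound holds for real $s$, and the second for $|\operatorname{Im}s_j|\le\pi/4$. Apply the three-lines theorem along $\zeta\mapsto\operatorname{Re}s+\zeta\theta^{-1}\operatorname{Im}s$. It gives $|H|\le M_0^{1-\theta}(2^NM_1)^\theta$ for $|\operatorname{Im}s_j|\le\theta\pi/4$. The image of this region contains a polydisc $|w_j|\le c_\theta\rho_j$. Cauchy's inequalities at $w=0$ finish the proof. ∎

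For $B=\{a_1,\dots,a_n\}$, let $g_k$ be the number of sites between $I_{a_k}$ and $I_{a_{k+1}}$. Let $\vec y_k$ be the spatial displacement from the end of $a_k$ to the start of $a_{k+1}$. We regard $r'(B)$ as a function of those $\vec y_k$ for which $g_k\ge1$.

**Proposition IV.4.** *There is an absolute constant $c_*$ with the following property. Given $R\ge1$ and $\varepsilon>0$, let $\delta$ and then $\kappa$ be small enough. There is $\bar r$ with $\|\bar r\|_{R,\nu}\le\varepsilon$ such that*
$$\Big|\prod_k\partial_{\vec y_k}^{m_k}r'(B)\Big|\le\bar r(X_B)\prod_{a\in B\ \rm nontrivial}C_2^{|I_a|}\ \prod_k|m_k|!\Big(\frac{c_*}{g_k}\Big)^{|m_k|}.\tag{IV.5}$$

*Proof.* For $B'\subset B$, the expectation in $\mathcal W(B')$ equals
$$\big(\Omega,\ \mathsf O_1\mathsf T^{g_1}U(\vec y_1)\,\mathsf O_2\cdots\mathsf T^{g_{n-1}}U(\vec y_{n-1})\,\mathsf O_n\Omega\big).$$
Here $\mathsf O_k$ translates by $(|I_{a_k}|,\xi(a_k))$. If $a_k\in B'$, it also multiplies by $e^{iqA(a_k)}$, shifted so that the interval and the initial spatial position of $a_k$ start at $0$. These operators are contractions on $\mathcal H_0$.

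By (III.2), the expectation extends analytically to $|\operatorname{Im}y_k^j|\le g_k/45$, with modulus at most one. In the same region, (III.3) gives $|m_{st}|\le C(t-s)^{-2}$. Möbius inversion therefore yields $|r'(B)|\le C^{|X_B|}$ there.

Finite differences are averages of derivatives at real points. So Lemma IV.3 applies with $\rho=g_k/45$, with $M_1=C^{|X_B|}$, and with $M_0$ from Lemma IV.2. Take $\theta=1/400$. This gives (IV.5) with $\bar r(X)=C^{|X|}r_0(X)^{1-\theta}$.

Since $(1-\theta)/50-3\theta\ge\nu$, Hölder's inequality gives
$$\|\bar r\|_{R,\nu}\le\|r_0\|_{(CR)^2,1/50}^{1-\theta}\Big(\sum_{X:\,0\in\overline X}\Xi(X)^{-3}\Big)^\theta .$$
The last sum is at most $\sum_{n\ge0}(\pi^2/6-1)^n<3$. ∎

## V. The mass shell and the infrared exponent

### V.1 The cluster expansion

Walks without a cut have length at least $3T$. Put $w(a)=\kappa^{\operatorname{ex}(a)}e^{-i\vec P\cdot\xi(a)}$. Then, on $\mathcal S$,
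$$G_T=(\kappa e^{-E_C})^T\mathcal Z_T+O\big((8e\kappa)^{3T}\big),\qquad\mathcal Z_T=\sum_\sigma\prod_{a\in\sigma}w(a)\,\mathcal W(\sigma)\,e^{-\sum_{s<t}m_{st}},\tag{V.1}$$
where $\sigma$ runs over the atom families of walks with a cut. We expand $\mathcal Z_T$ in three kinds of *elements*. Each has a support, a reach and a majorant $\varphi_b$. The factor associated with an element depends only on the atoms meeting its support.

*Block bonds.* By (IV.4), $\mathcal W(\sigma)$ is the sum of $\prod r'(B)$ over collections of pairwise unlinked blocks. In a walk, $\vec y_k$ is the sum of the displacements of the atoms in gap $k$. For such an atom, let $\nabla_a$ be the difference operator in $\vec y_k$ with step $\xi(a)$. Then
$$r'(B)=\prod_{a\text{ in the gaps}}\Big(1+\sum_{t\in I_a}|I_a|^{-1}\nabla_a\Big)r'(B)\Big|_{\vec y=0}.$$

A term of this product is labelled by the intervals of $B$ and by the set $J$ of chosen sites. We call this label a block bond. Its support is $X_B\cup J$, and its reach is $\overline{X_B}$. Its factor is zero unless the intervals are those of atoms of $\sigma$ and the sites of $J$ lie in distinct atoms.

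By (IV.1), $|I_a|^{-1}\nabla_a$ is a combination of translated unit differences with total coefficient at most $\delta$. Let $J_k$ be the part of $J$ in gap $k$. By (IV.5), we may use the majorant
$$\bar r(X_B)\prod_k|J_k|!\,(c_*\delta/g_k)^{|J_k|}.$$
The factors $C_2^{|I_a|}$ are assigned to the atoms, each of which belongs to at most one block. If $c_*e^3\delta\le\frac12$, the sum over $J_k$, with the extra weight $e^{3|J_k|}$, is at most $2$. A given set $X_B$ has at most $2^{|X_B|}$ divisions into intervals.

*Pair bonds.* For $t-s=L$,
$$m_{st}=Z_3q^2L^{-2}\,\xi_s\cdot D^0(1,\eta)\,\xi_t,\qquad\eta=L^{-1}\sum_{s\le t'<t}\xi_{t'}.$$
The function $D^0(1,\cdot)$ is analytic and bounded on the polydisc of radius $1/4$. Expand it in monomials of the $\xi_{t'}$. Write $-m_{st}=\sum_Ju_{stJ}$, where $J$ is the set of sites strictly between $s$ and $t$ that occur in a monomial. Since $|\xi_{t'}|_1\le\delta$, for small $\delta$ we have
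$$\sum_Je^{4(|J|+2)}\sup|u_{stJ}|\le C\delta^2L^{-2}.\tag{V.2}$$
The pair bond $(s,t,J)$ has *range* $L$, factor $e^{u_{stJ}}-1$, and majorant $2\sup|u_{stJ}|$. Its support and its reach are $\{s,t\}\cup J$.

*Nontrivial atoms.* An atom has support and reach $I_a$, and majorant $(e\kappa_0)^{\operatorname{ex}(a)}(eC_2)^{|I_a|}$. At most $C^n$ atoms with $|I_a|=n$ contain a given site. The extra factor $e^{|I_a|}$ allows us to insert
$$\exp\sum_tz_t\cdot\xi_t,\qquad|z_t^j|\le1/\delta,\tag{V.3}$$
into the weights.

Choose $\delta$ small, using Proposition IV.4 with $R=4e^3$. Then choose $\kappa_0$ small, using (IV.1). We can arrange that, for all $t$,
$$\sum_{b:\,t\in X_b^*}\varphi_b\,e^{3|X_b|}\,|\overline{X_b}|^{\nu}\le\frac1{10},\tag{V.4}$$
and that the pair bonds of range $L$ contribute at most $L^{-2+\nu}/100$.

A *polymer* $\Gamma$ is a finite family of elements connected by intersection of supports, with disjoint atoms and pairwise unlinked blocks. Its activity $\zeta(\Gamma)$ is the product of its weights $w(a)$ and bond factors, evaluated with trivial atoms on the remaining levels. Two polymers are compatible if their supports are disjoint and their blocks do not cross. Then $\mathcal Z_T$ is the partition function of this polymer gas.

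We use the Kotecký–Preiss theorem [17] in the following form. Suppose that $a,d\ge0$ and
$$\sum_{\Gamma'\text{ incompatible with }\Gamma}|\zeta(\Gamma')|\,e^{a(\Gamma')+d(\Gamma')}\le a(\Gamma)\quad\text{for all }\Gamma.$$
Then $\log\mathcal Z=\sum_{\mathfrak c}\Phi(\mathfrak c)$, where $\mathfrak c$ runs over *clusters*, that is, finite sets of polymers connected by incompatibility. The number $\Phi(\mathfrak c)$ is an analytic function of the activities in $\mathfrak c$, and it vanishes if one of them does. The sum of $|\Phi(\mathfrak c)|\exp\sum_{\Gamma'\in\mathfrak c}d(\Gamma')$ over the clusters incompatible with $\Gamma$ is at most $a(\Gamma)$.

By (V.4) and Lemma IV.1, the hypothesis holds with
$$a(\Gamma)=\sum_{b\in\Gamma}|X_b|,\qquad d(\Gamma)=a(\Gamma)+\nu\sum_{b\in\Gamma}\log|\overline{X_b}| .$$
Add a test polymer of zero activity, with $a=1$, which is incompatible with all polymers reaching $t$. This gives
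$$\sum_{\mathfrak c\text{ reaching }t}|\Phi(\mathfrak c)|\,N(\mathfrak c)\,(1+\operatorname{diam}\mathfrak c)^\nu\le1,\tag{V.5}$$
where $N(\mathfrak c)$ is the number of elements.

The bound persists if we add bonds or enlarge majorants, provided that the left side of (V.4) stays below $1$. Enlargement factors can be included in $e^d$, and then appear in (V.5). The same statements hold with $\nu$ replaced by $0$.

All this applies also to the translation-invariant system of bulk atoms on $\mathbb Z$. Let $\sum'$ denote a sum over its clusters modulo translation. We define
$$f={\sum_{\mathfrak c}}'\Phi(\mathfrak c),\qquad E=-\log\kappa+E_C-f,\qquad u=\sum_{\mathfrak c}\nabla_{z_0}\Phi(\mathfrak c)\Big|_{z=0}.\tag{V.6}$$
These functions are analytic on $\mathcal S$. By (V.5) and Cauchy's formula, $|f|\le1$ and $|u^j|\le\delta$. The momentum enters as a constant $z_t=-i\vec P$ in (V.3). Therefore $\nabla f=-iu$, that is,
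$$u=-i\nabla E.\tag{V.7}$$

### V.2 The logarithmic term

Let $L(\mathfrak c)$ be the largest range of a pair bond in $\mathfrak c$, with $L(\mathfrak c)=0$ if there is none. Put
$$a_L={\sum_{L(\mathfrak c)=L}}'\Phi(\mathfrak c),\qquad\beta=-Z_3q^2\,u\cdot D^0(1,u)\,u.\tag{V.8}$$

**Lemma V.1.** *Uniformly on $\mathcal S$, one has $a_L=\beta L^{-2}+O(L^{-2-\nu})$.*

*Proof.* Consider the bulk system on $[1,N]$. Keep $m_{st}$ for $t-s<L$, multiply it by $\tau\in[0,1]$ for $t-s=L$, and drop it for $t-s>L$. Let $\langle\cdot\rangle_\tau$ be the corresponding normalized complex expectation. Differentiation of the logarithm of the partition function gives
$$a_L=-\lim_{N\to\infty}\frac1N\sum_s\int_0^1\langle m_{s,s+L}\rangle_\tau\,d\tau .\tag{V.9}$$

Put $t=s+L$. Let $H=\xi_s^i\xi_t^jh(\eta)$, where $h$ is analytic and bounded by $C$ on the polydisc of radius $1/8$. As in (V.2), inserting $e^{\lambda H}$ with $|\lambda|\le c$ adds bonds that are admissible for $\nu=0$. All of them contain $s$. By (V.5) and Cauchy's inequality, $|\langle H\rangle_\tau|\le C$, also in the presence of (V.3).

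Now take $z_{t'}=ze_l$ for $s\le t'<t$, and apply Cauchy's inequality in $z$. This gives
$$|\langle\eta^l;H\rangle_\tau|\le C/L .$$

Suppose that $[s,t]$ has distance at least $L$ from the boundary, and let $t'\in[s,t]$. The clusters that contain $t'$ and have diameter less than $L$ are the same as in the full system on $\mathbb Z$. Clusters containing both $s$ and $t$ have diameter at least $L$. Hence
$$\langle\xi_{t'}\rangle_\tau=u+O(L^{-\nu}),\qquad\langle\xi_s^i;\xi_t^j\rangle_\tau=O(L^{-\nu}).$$
In particular, $\langle(\eta^l-u^l)H\rangle_\tau=O(L^{-\nu})$.

Write $D^0(1,\eta)=D^0(1,u)+\sum_l(\eta^l-u^l)h_l(\eta)$, where the entries of $h_l$ belong to the class above. We obtain $L^2\langle m_{st}\rangle_\tau=-\beta+O(L^{-\nu})$. The remaining values of $s$ give bounded terms, and their number is independent of $N$. The claim follows from (V.9). ∎

**Lemma V.2.** *Uniformly on $\mathcal S$,*
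$${\sum_{\mathfrak c}}'|\Phi(\mathfrak c)|\,\big(\operatorname{diam}\mathfrak c-L(\mathfrak c)\big)(1+\operatorname{diam}\mathfrak c)^\nu\le C .$$

*Proof.* The intervals $\overline{X_b}$ of the elements cover the whole span of the cluster. So $\operatorname{diam}\mathfrak c-L(\mathfrak c)$ is at most the sum of two quantities. The first is the number of sites reached by atoms and block bonds. Its contribution is at most $1$, by (V.5) and translation invariance. The second is the sum of $1+L'$ over the ranges $L'$ of the pair bonds, with one longest pair bond omitted.

Fix $L'\le L$. Enlarge the majorants of the pair bonds of range $L''$ by the factor $(L'')^{2-\nu}$, for $L''\in\{L',L\}$. This is admissible. Hence the clusters containing two distinct pair bonds of ranges $L$ and $L'$ contribute at most $(LL')^{-2+\nu}$ to (V.5). It remains to note that
$$\sum_{L'\le L}(1+L')(LL')^{-2+\nu}<\infty .\qquad∎$$

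### V.3 Proofs of the main results

*Proof of the Theorem.* A cluster contributing to $\log\mathcal Z_T$ either lies in $[1,T-1]$ or contains $0$ or $T$. By (V.5), those containing both $0$ and $T$ contribute $O(T^{-\nu})$.

Clusters containing only one of these two sites have weights independent of $T$, up to translation. Their sum converges at the rate $T^{-\nu}$ to a bounded analytic function.

The clusters in $[1,T-1]$ contribute
$$(T-1)f-{\sum_{\mathfrak c}}'\Phi(\mathfrak c)\min(\operatorname{diam}\mathfrak c,\,T-1).$$
By Lemma V.2, the last sum equals
$$\sum_La_L\min(L,T-1)+{\sum_{\mathfrak c}}'\Phi(\mathfrak c)\big(\operatorname{diam}\mathfrak c-L(\mathfrak c)\big)+O(T^{-\nu}).$$
Lemma V.1 now gives
$$\log\mathcal Z_T=Tf-\beta\log T+\log Z+O(T^{-\nu}),$$
where $\log Z$ is bounded and analytic on $\mathcal S$. Since $|f|\le1$, the remainder in (V.1) is exponentially smaller than the main term when $\kappa_0$ is small. This proves (I.5).

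For real $\vec P$, we have $G_T\ge0$ and $|\operatorname{Im}E|\le1$. So (I.5) forces $E$ and $\beta$ to be real and $Z$ to be positive. Put $\vec v=\nabla E$. By (III.3), (V.7) and (V.8),
$$\beta=\frac{Z_3q^2}{16\pi^3}\int_{S^2}\frac{v^2-(\vec n\cdot\vec v)^2}{(1-\vec n\cdot\vec v)^2}\,d\vec n=\frac{Z_3\alpha}{\pi}\Big(\frac1v\log\frac{1+v}{1-v}-2\Big).$$

To prove (I.6), replace $\kappa$ in the weights $w(a)$ by a complex number $\kappa'$ with $|\kappa'|\le\kappa_0$, leaving the vacuum unchanged. Then $f$ is analytic in $\kappa'$ and bounded by $1$. It is the uniform limit of $T^{-1}\log\mathcal Z_T$. At $\kappa'=0$ it does not depend on $\vec P$, and
$$\partial_{\kappa'}\log\mathcal Z_T\big|_{\kappa'=0}=\sum_{\operatorname{ex}(\gamma)=1}e^{-i\vec P\cdot\xi(\gamma)}\frac{\langle e^{iqA(\gamma)}\rangle}{\langle e^{iqA(\gamma_0)}\rangle}.$$
Here $\gamma_0$ is the straight walk, and $\gamma$ has one spatial step, at some time $s$.

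Expand the logarithms of both expectations in cumulants of linear observables. Terms with $s\notin\overline X$ cancel by translation invariance. By Propositions II.2 and III.2 and the bound $\|\mathcal C-\Pi\|\le C\kappa^4$, the remaining terms converge, as $\kappa\to0$, to
$$-\tfrac12q^2D^{\rm free}_{11}(0)=-\tfrac13q^2c_0 .$$
The convergence is uniform in $s$ and $T$.

Taylor's formula in $\kappa'$ now gives, uniformly on $\mathcal S$,
$$E(\vec P)-E(0)=2\kappa\,e^{-4\pi\alpha c_0/3}\sum_j(1-\cos P^j)+o(\kappa).$$
By lattice symmetry, $\partial E/\partial P^j$ is odd and $2\pi$-periodic in $P^j$. It is therefore divisible by $\sin P^j$, and Cauchy's inequalities yield (I.6). ∎

*Proof of the Corollary.* By (I.4) and (I.5), the support of $\rho_{\vec P}$ begins at $E(\vec P)$, and
$$\int e^{-T(\lambda-E(\vec P))}\,d\rho_{\vec P}(\lambda)\sim Z(\vec P)\,T^{-\beta(\vec P)} .$$
By monotonicity, this holds for real $T\to\infty$. Karamata's Tauberian theorem gives the threshold law.

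There is an atom exactly when $\beta(\vec P)=0$, that is, when $\nabla E(\vec P)=0$. By (I.6), this means $\vec P\in\pi\mathbb Z^3$. The Hessian at $0$ is a multiple of the identity by cubic symmetry, and (I.6) gives its value. ∎

**Remark.** Since $\beta(\vec P)=O(|\vec P|^2)$, Laplace's method gives, for fixed $\vec x$,
$$\langle\phi_0\bar\phi_{(T,\vec x)}\rangle\sim Z(0)\Big(\frac{m_r}{2\pi T}\Big)^{3/2}e^{-TE(0)} .$$
For the Coulomb dressing in this model, the power correction anticipated in [12] is therefore absent at fixed position. It appears at fixed momentum with nonzero velocity.
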